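\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,mathrsfs}

\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OOO}{\mathscr{O}}
\newcommand{\NNN}{\mathscr{N}}
\newcommand{\LLL}{\mathscr{L}}
\newcommand{\MMM}{\mathscr{M}}
\newcommand{\FFF}{\mathscr{F}}
\newcommand{\III}{\mathcal{I}}
\newcommand{\qq}{\sim_{\QQ}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{case}[theorem]{}
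\numberwithin{equation}{theorem}

\begin{document}

\title{Birationally rigid points and $G$-Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $G$-Fano variety of dimension at least three, together with the group $G$,
can be recovered from the local ring of one smooth point on a birational model.
The birational self-maps defined at this point are exactly the elements of $G$.
\end{abstract}

\maketitle

\section{Introduction}
We work over $\CC$. A \emph{Fano variety} is a normal projective variety $V$ with terminal
singularities and ample $-K_V$. It need not be Gorenstein or $\QQ$-factorial.
If $G\subset\Aut(V)$ is a finite group with $\rk\Cl(V)^G=1$, then $V$ is called a
\emph{$G$-Fano variety}. Rational $G$-Fano varieties are the central objects in the study of finite
subgroups of the Cremona group \cite{Pro12}. For example, Prokhorov \cite{Pro16} proved that a
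Gorenstein $G$-Fano threefold of the main series and of genus $12$ is either smooth or a particular
kind of one-nodal threefold. These threefolds are rational, so their function fields do not tell them
apart. One uses the action of $G$ to restore some rigidity, and this works only for suitable groups.

We show that rigidity can always be restored by marking a single \emph{smooth point} on a birational model.
Earlier results suggest that such a point carries little information.
All smooth points of rational surfaces have isomorphic local rings.
Gromov \cite[p.~885]{Gro} asked whether every smooth rational variety is \emph{uniformly rational},
that is, covered by open subsets of an affine space. This is true after stabilization:

\begin{theorem}[{Banecki \cite[Theorem 1.6]{Ban25}}]\label{th-banecki}
If $X$ is a smooth rational variety, then $X\times\mathbb A^2$ is uniformly rational.
\end{theorem}

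Our main results are the next two theorems. They are proved in \S\ref{sec-proof}.

\begin{theorem}\label{th-main}
Let $V$ be a Fano variety of dimension $n\ge 3$ and let $G\subset\Aut(V)$ be a finite, possibly trivial,
group. Assume that $V$ is $G$-Fano or smooth. Then there exist a smooth projective $G$-variety $X$,
a non-empty smooth closed $G$-invariant subset $B\subset X$ of pure codimension $2$ on which $G$ acts freely,
and a $G$-equivariant birational map $\chi:X\dashrightarrow V$, regular on $X\setminus B$,
such that for every point $x\in B$ the following assertions hold.
\begin{enumerate}
\item[(i)] A birational self-map of $X$ is defined at $x$ if and only if it belongs to $G$.
\item[(ii)] No birational map from $X$ to a Fano variety is defined at $x$.
\end{enumerate}
\end{theorem}

The maps in (i) are not assumed to be equivariant, to fix $x$, or to be local isomorphisms at $x$.
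We call any triple $(X,B,\chi)$ given by the construction of \S\S\ref{sec-pencil}--\ref{sec-constr}
a \emph{rigidification} of $(V,G)$.

\begin{theorem}\label{th-torelli}
Let $(X,B,\chi)$ and $(X',B',\chi')$ be rigidifications of $(V,G)$ and $(V',G')$.
Let $\varphi:X\dashrightarrow X'$ be a birational map defined at some point of $B$.
Then $\chi'\circ\varphi\circ\chi^{-1}$ is an isomorphism $V\to V'$, and it conjugates $G$ onto $G'$.
In particular, for $x\in B$ the $\CC$-algebra $\OOO_{X,x}$ determines the pair $(V,G)$ up to isomorphism.
\end{theorem}

The case $V=\PP^n$, $G=\{1\}$ gives the following.

\begin{corollary}\label{cor-rational}
For every $n\ge3$ there is a smooth projective rational $n$-fold $X$ with a subvariety $B$ of codimension $2$
that lies in the indeterminacy locus of every birational self-map of $X$ other than the identity.
The regular local rings $\OOO_{X,x}$, $x\in B$, are pairwise non-isomorphic $\CC$-algebras,
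and none of them has a non-trivial automorphism.
\end{corollary}

Thus every finite subgroup of the Cremona group that comes from a rational $G$-Fano variety is the set of
all Cremona transformations defined at one smooth point of a rational variety.
Moreover, the isomorphism classes of rational $G$-Fano threefolds, among them all those of \cite{Pro16},
inject into the isomorphism classes of regular local rings with fraction field $\CC(z_1,z_2,z_3)$.
By Theorem \ref{th-banecki}, all these rings become isomorphic after adjoining two variables and localizing.

The closest earlier work concerns Gromov's question. Bogomolov and B\"ohning \cite{BB} proved uniform
rationality in several cases by moving points with birational self-maps. They also noticed that certain
non-algebraic small resolutions of nodal cubic threefolds have points at which no bimeromorphic map to $\PP^3$
is defined. These resolutions contain curves homologous to zero, and our $B$ may be viewed as a projective
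substitute for such a curve. The preprint \cite{Kar} announces varieties of dimension at least $4$ that are
rational but not uniformly rational; see \cite{Ban24} for further discussion of the question.
The varieties in Corollary \ref{cor-rational} are not uniformly rational, but this is only a by-product.
Our aim is to determine \emph{all} birational self-maps defined at a point, and to reconstruct $(V,G)$.

Here is the idea of the proof. We take a pencil of pluri-anticanonical divisors on $V$ and a rational curve $C$
in one of its members. We make the normal bundle of $C$ negative by blowing up subvarieties that have huge degree
but meet $C$ in few points. Then we perform an antiflip, which replaces $C$ with $B$.
A linear system with no base point at $x\in B$ has non-positive degree on $C$ after the blowups.
Since the centres have huge degree, this forces the system to be numerically close to a multiple of the pencil.
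Hence it has no maximal singularities on $V$, and the Noether--Fano method \cite{IM,Cor} applies.

We do not treat $G$-Mori fibre spaces over a base of positive dimension.

\section{Preliminaries}
\textbf{Standard notation.}
\begin{itemize}
\item $V$ is a Fano variety of dimension $n\ge3$, and $K=K_V$;
\item $V^{\mathrm{sm}}$ is the smooth locus of $V$; its complement has codimension $\ge3$;
\item $V^{\mathrm q}\to V$ is a fixed small $\QQ$-factorialization \cite{BCHM};
\item $\deg\Gamma=(-K)^{\dim\Gamma}\cdot\Gamma$ for a subvariety $\Gamma\subset V$;
\item $\NNN_{C/U}$ is the normal bundle of $C$ in $U$;
\item $\MMM_U$ is the proper transform of a linear system $\MMM$ on a model $U$.
\end{itemize}
The group $\Cl(V)$ is finitely generated. On a smooth projective model of $V$, numerical and
$\QQ$-linear equivalence of divisors coincide.

A linear system is \emph{mobile} if it has positive dimension and no fixed components.
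The multiplicity of a linear system along a subvariety or a valuation is the minimum over its members.
Discrepancies of a pair $(U,c\MMM)$ are computed with these multiplicities.
We use the standard fact that $(U,c\MMM)$ is terminal if $U$ is smooth and $c\mult_y\MMM<1$ for all $y\in U$.
For a mobile system $\MMM$ on $V$ define $\nu(\MMM)>0$ by
\[
\MMM\cdot(-K)^{n-1}=\nu(\MMM)\,(-K)^n .
\]

\begin{lemma}\label{lem-mult}
Let $\Gamma\subset V$ be an irreducible subvariety of codimension $2$. For every mobile system $\MMM$ on $V$,
\[
\mult_\Gamma\MMM\le w(\Gamma)\,\nu(\MMM),\qquad\text{where}\quad
w(\Gamma):=\sqrt{(-K)^n/\deg\Gamma}.
\]
\end{lemma}

\begin{proof}
Let $H=-kK$ be very ample and let $\Lambda\subset V^{\mathrm{sm}}$ be the smooth surface cut out by $n-2$
general members of $|H|$. The system $\MMM|_\Lambda$ is mobile. It has multiplicity at least
$\mult_\Gamma\MMM$ at each of the $k^{n-2}\deg\Gamma$ points of $\Gamma\cap\Lambda$.
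By the Hodge index theorem,
\[
(\mult_\Gamma\MMM)^2\,k^{n-2}\deg\Gamma\le(\MMM|_\Lambda)^2\le\nu(\MMM)^2\,k^{n-2}(-K)^n. \qedhere
\]
\end{proof}

\begin{definition}
A mobile system $\MMM$ on $V$ is \emph{tame} if, for $c=2/\nu(\MMM)$, the pair $(V^{\mathrm q},c\MMM)$
is terminal, the class $K+c\MMM$ is big, and some positive multiple of this class has no fixed components.
\end{definition}

\begin{remark}\label{rem-interior}
The last two conditions hold for every class in $\Cl(V)\otimes\QQ$ sufficiently close to $-K$.
Indeed, let $D_1,\dots,D_r$ generate $\Cl(V)$. For $N$ large and divisible, the sheaves
$\OOO_V(\pm D_i-NK)$ are globally generated. A class close to $-K$ is a positive combination of $-K$ and
the classes $\pm D_i-NK$.
\end{remark}

We need the following variant of the Noether--Fano inequality (cf. \cite{Cor}).

\begin{lemma}\label{lem-NF}
Let $g:V\dashrightarrow V'$ be a birational map of Fano varieties. Let $\MMM'$ be a mobile system of
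Cartier divisors on $V'$ such that $\MMM'\qq-\nu'K_{V'}$ and the pair $(V',\frac2{\nu'}\MMM')$ is terminal.
If the proper transform $\MMM$ of $\MMM'$ on $V$ is tame, then $g$ is an isomorphism.
\end{lemma}

\begin{proof}
Take a common resolution $p:\hat V\to V^{\mathrm q}$, $q:\hat V\to V'$ and put $\nu=\nu(\MMM)$.
The class $K_{\hat V}+\frac1{\nu'}\MMM_{\hat V}$ is represented by an effective $\QQ$-divisor.
So is its push-forward $K+\frac1{\nu'}\MMM$, whence $\nu\ge\nu'$.
Put $c=2/\nu\le2/\nu'$. Both pairs are terminal with coefficient $c$, so
\[
D:=K_{\hat V}+c\MMM_{\hat V}\ \qq\ p^*(K_{V^{\mathrm q}}+c\MMM)+E\ \qq\ q^*(K_{V'}+c\MMM')+E'.
\]
Here $E$ (resp. $E'$) is a combination, with positive coefficients, of all the $p$-exceptional
(resp. $q$-exceptional) divisors.

By the first expression, $D$ is big, and the prime divisors in its stable base locus are exactly the
$p$-exceptional ones. Hence $K_{V'}+c\MMM'$ is big. Being proportional to $K_{V'}$, it is ample.
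By the second expression, the prime divisors in the stable base locus of $D$ are exactly the $q$-exceptional ones.
Therefore $g$ is an isomorphism in codimension one. It identifies the anticanonical rings of $V$ and $V'$,
so it is an isomorphism.
\end{proof}

A morphism $u:\PP^1\to V^{\mathrm{sm}}$ is \emph{very free} if $u^*T_V$ is ample.

\begin{theorem}\label{th-free}
\textup{(i)} The smooth locus of a Fano variety contains a very free rational curve.

\textup{(ii)} On a smooth Fano variety, every rational ray in the interior of the nef cone of curves
is generated by the class of a very free rational curve.
\end{theorem}

Part (i) is classical for smooth varieties \cite[Chapters IV, V]{Kol}. It is due to Jovinelly, Lehmann and Riedl
for threefolds (\cite{JLR25}, \cite[Theorem 5.6]{JLR26}) and to Xu in general \cite[\S1]{Xu}.
Part (ii) is \cite[Theorem 5.7]{JLR26}. For smooth $G$-Fano varieties, and hence for
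Corollary \ref{cor-rational}, only the classical case is needed.

\begin{case}\label{setup}
From now on $(V,G)$ is as in Theorem \ref{th-main}. Let $\Delta\subset V$ be the union, possibly empty, of the
prime divisors that are fixed pointwise by a non-trivial element of $G$.
There is a $G$-invariant open subset $V^\circ\subset V^{\mathrm{sm}}$, with complement of codimension $\ge2$,
which has the following properties. The group $G$ acts freely on $V^\circ\setminus\Delta$.
At each point of $V^\circ\cap\Delta$ the divisor $\Delta$ is smooth, and the stabilizer is a cyclic group that
fixes $\Delta$ pointwise near this point.
\end{case}

\begin{lemma}\label{lem-curve}
There is a smooth rational curve $C\subset V^\circ$ such that
\begin{enumerate}
\item[(i)] $C$ is transversal to $\Delta$, and $C\to V/G$ is an embedding;
\item[(ii)] for some $\kappa>0$ we have $D\cdot C=\kappa\,D\cdot(-K)^{n-1}$ for all $D\in\Cl(V)$.
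\end{enumerate}
\end{lemma}

\begin{proof}
We first find a very free curve satisfying (ii). If $V$ is smooth, apply Theorem \ref{th-free}(ii) to the class
$(-K)^{n-1}$. If $V$ is $G$-Fano, take a very free curve in $V^{\mathrm{sm}}$. Deform its $G$-translates so that they
form a chain, and smooth this chain to a very free curve \cite[II.7.6]{Kol}.
The resulting linear function on $\Cl(V)$ is $G$-invariant. Since $\rk\Cl(V)^G=1$, it satisfies (ii).

Let $u:\PP^1\to V^{\mathrm{sm}}$ be a general deformation of this curve. As $H^1(u^*T_V(-2))=0$, evaluation at
two distinct points and evaluation of the $1$-jet at one point are smooth morphisms on the space of maps.
For $s\ne t$ and $g\in G$, the condition $u(s)=g\,u(t)$ has codimension $n>2$. Hence it never holds for our $u$.
Each of the following conditions on the $1$-jet at $t$ has codimension at least $2$, so it never holds either:
\begin{itemize}
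\item $u(t)\notin V^\circ$, or $u'(t)=0$;
\item $u(t)\in\Delta$, and $u'(t)$ is an eigenvector of the stabilizer of $u(t)$.
\end{itemize}
This gives (i).
\end{proof}

\section{Antiflips of rational curves}
In this section $U$ is a smooth quasi-projective variety of dimension $n\ge3$.

\begin{case}\label{contractible}
Call a connected projective curve $\Theta\subset U$ \emph{contractible} if, as a set, it is a connected component
of a fibre of a morphism from a neighbourhood of $\Theta$ to a projective space.
Compactify this morphism and take its Stein factorization. After shrinking $U$ around $\Theta$ we obtain
a projective morphism $\pi:U\to U_0$ to a normal affine variety such that $\pi_*\OOO_U=\OOO_{U_0}$ and
$\Theta=\pi^{-1}(o)$ for a point $o\in U_0$.

Let $\III$ be the ideal of $\Theta$, let $\LLL$ be a line bundle on $U$, and suppose that
\begin{equation}\label{eq-formal}
H^1(\Theta,\ \III^j/\III^{j+1}\otimes\LLL)=0\qquad\text{for all } j\ge r .
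\end{equation}
By the theorem on formal functions, $R^1\pi_*(\III^r\otimes\LLL)$ vanishes at $o$.
So, after shrinking $U_0$, every section of $\LLL\otimes\OOO_U/\III^r$ extends to $U$.
\end{case}

\begin{case}\label{crossing}
Let $C\subset U$ be a smooth rational curve. A subvariety $\Gamma$ of codimension $2$ \emph{crosses} $C$ at a
point $p\in C\cap\Gamma$ if it is smooth at $p$ and $T_pC\not\subset T_p\Gamma$.
In suitable analytic coordinates we then have
\[
C=\{z_1=\dots=z_{n-1}=0\},\qquad \Gamma=\{t=z_1=0\}.
\]
On the blowup of $\Gamma$, the proper transform of $C$ is given by $z_1/t=z_2=\dots=z_{n-1}=0$.
It meets the exceptional divisor transversally over $p$. Near $p$, its normal bundle is the kernel of the map
$\NNN_{C/U}\to\CC_p$ defined by $dz_1$.
\end{case}

\begin{lemma}\label{lem-contract}
Suppose that the ideal of $C$ is generated by regular functions on $U$.
Let $U'\to U$ be the blowup of disjoint smooth subvarieties $\Gamma_1,\dots,\Gamma_s$, each of which meets $C$ at
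exactly one point and crosses it there. Then the proper transform $C'\subset U'$ is contractible.
\end{lemma}

\begin{proof}
Let $E_i$ be the exceptional divisors and let $l_i\subset E_i$ be the fibre over $C\cap\Gamma_i$.
The curve $\Theta=C'\cup l_1\cup\dots\cup l_s$ is a tree of smooth rational curves, so $H^1(\OOO_\Theta)=0$.
In the coordinates of \ref{crossing} one sees that the ideal of $C$ pulls back to the ideal $\III$ of the reduced
curve $\Theta$. Thus $\III$ is generated by regular functions. In particular, $\Theta$ is contractible and
all the sheaves $\III^j/\III^{j+1}$ are globally generated.

Let $L$ be the pull-back of an ample divisor on $U$ and put $\LLL=\OOO(sL-(L\cdot C')\sum E_i)$.
It has degree $0$ on $C'$ and positive degree on each $l_i$, so $\LLL|_\Theta$ is globally generated.
A globally generated sheaf on $\Theta$ has no first cohomology. Hence \eqref{eq-formal} holds with $r=1$,
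and $\LLL$ is generated by its sections near $\Theta$.
These sections define a morphism that is constant on $C'$ and finite on each $l_i$.
Together with the generators of $\III$, it exhibits $C'$ as a connected component of a fibre.
\end{proof}

\begin{proposition}\label{prop-antiflip}
Let $C\subset U$ be a contractible smooth rational curve with
\begin{equation}\label{eq-normal}
\NNN_{C/U}\simeq\OOO(-a)^{\oplus(n-2)}\oplus\OOO(-a-1),\qquad a\ge1 .
\end{equation}
Assume that some line bundle $\LLL$ on $U$ has degree $1$ on $C$.
Then, after shrinking $U$ around $C$, there exist a smooth variety $U^+$, projective and birational over $U_0$,
and a smooth projective subvariety $B^+\subset U^+$ of codimension $2$ lying over $o$, such that:
\begin{enumerate}
\item[(i)] if $\tilde U$ is the blowup of $U^+$ along $B^+$, then $\tilde U\dashrightarrow U$ is a morphism;
\item[(ii)] if $E\subset\tilde U$ is the exceptional divisor of this blowup, then a general fibre $\ell$ of
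$E\to B^+$ is mapped isomorphically onto $C$, and $\ell$ meets no exceptional divisor of $\tilde U\to U$ other than $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\NNN_{C/U}=\bigoplus\OOO(-a_i)$. Let $T$ be the total space of this bundle and let $T\to T_0$ be the
contraction of the zero section to a point $0\in T_0$.

\emph{Reduction to $T$} (cf. \cite{Gra}). The bundle $\III^j/\III^{j+1}$ is a sum of line bundles of degree $\ge ja$.
So \eqref{eq-formal} holds for $\LLL$ with $r=1$. Since $2a\ge a+1$, it also holds for each $\LLL^{-a_i}$ with $r=2$.
Therefore a basis of $H^0(C,\LLL)$ extends to two sections of $\LLL$, and the inclusions of the summands
$\OOO(a_i)\subset\III/\III^2$ extend to sections of $\III\otimes\LLL^{-a_i}$.
Near $C$ these sections define a morphism $U\to T$. It maps $C$ isomorphically onto the zero section and
is \'etale along $C$.

By the theorem on formal functions, the induced morphism $U_0\to T_0$ is \'etale at $o$.
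Shrink $U_0$ so that this morphism is \'etale and $o$ is the only point over $0$.
The proper morphism $U\to U_0\times_{T_0}T$ is \'etale and bijective over $o$, so after a further shrinking it is an
isomorphism. It is now enough to treat $T$ and to pull back to $U_0$.

\emph{The toric case.} Take a lattice with basis $e_0,y_1,\dots,y_{n-1}$ and put
\[
v=\sum a_iy_i,\qquad e_1=v-e_0,\qquad \sigma_0=\langle y_1,\dots,y_{n-1}\rangle .
\]
The fan of $T$ has the maximal cones $\langle e_0,\sigma_0\rangle$ and $\langle e_1,\sigma_0\rangle$.
Their union is the cone of $T_0$. By \eqref{eq-normal}, the vector $v$ is primitive and lies in the interior of $\sigma_0$.
By star subdivisions, starting with the one at $v$, we obtain a smooth subdivision $\Sigma$ of $\sigma_0$ that
contains the ray $\langle v\rangle$ and carries a strictly convex rational piecewise linear function $h$.
Let $\tilde T\to T$ be the smooth toric variety with cones $\langle e_j,\sigma\rangle$, where $j=0,1$ and $\sigma\in\Sigma$.

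Extend $h$ linearly to these cones by setting $h(e_0)=h(e_1)=h(v)/2$.
The extension is strictly convex across every wall containing $e_0$ or $e_1$.
The remaining walls are the maximal cones $\sigma\in\Sigma$.
Let $h_\sigma$ be the linear function that agrees with $h$ on $\sigma$. The bend across $\sigma$ equals
\[
h(e_0)+h(e_1)-h_\sigma(v)=h(v)-h_\sigma(v).
\]
This is non-negative, and it is zero exactly when $v\in\sigma$.
So the extension is convex, and its domains of linearity are
\[
\langle e_j,\sigma\rangle\quad\text{for } v\notin\sigma,\qquad\qquad
\langle e_0,e_1,\tau\rangle\quad\text{for }\sigma=\langle v,\tau\rangle .
\]
All these cones are smooth because $v=e_0+e_1$. They define a smooth toric variety $T^+$, projective over $T_0$.

Let $B^+\subset T^+$ be the orbit closure given by $\langle e_0,e_1\rangle$. It lies over $0$, since $v$ is interior.
The blowup of $B^+$ is the star subdivision at $v$, that is, $\tilde T$. This proves (i).
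The divisor $E$ corresponds to $v$, so it is mapped onto the zero section of $T$.
A fibre $\ell$ over the open orbit of $B^+$ meets only two other toric divisors, those of $e_0$ and $e_1$,
and it meets each of them transversally at one point. These two divisors are fibres of $\tilde T\to\PP^1$
and are not exceptional over $T$. This proves (ii).
\end{proof}

\begin{remark}
For $n=3$ one can take for $\Sigma$ the fan with rays $(1,0)$, $(1,1)$, and $(i,i+1)$ for $0\le i\le a$.
Then $e_0+e_1=(1,1)+(a-1,a)$. So $B^+$ is a $(-1,-1)$-curve, and $U^+\dashrightarrow U$ becomes a morphism
after a single Atiyah flop. For $a=1$ this is the familiar resolution of Francia's flip \cite{Fra}.
\end{remark}

\section{A pencil of pluri-anticanonical divisors}\label{sec-pencil}

\begin{case}\textbf{Set-up.}\label{pencil}
Fix a curve $C$ as in Lemma \ref{lem-curve} and a projective resolution $\tilde V\to V^{\mathrm q}$ that is an
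isomorphism over $V^{\mathrm{sm}}$. Take $H=-kK$ with $k\ge4$ so large and divisible that the following hold.
The divisor $\frac12H$ is very ample. The divisor $H$ is the pull-back of a very ample divisor $\bar H$ on $V/G$.
The sections of $\bar H$ vanishing on the image $\bar C$ of $C$ generate its ideal and embed its complement.

Let $s_0$ be a general section of $\bar H$ vanishing on $\bar C$, and let $s_1$ be a general section of $\bar H$.
They define $G$-invariant divisors $S_0,S_1\in|H|$. Let $\FFF$ be the pencil that they generate, and put
\[
Z=S_0\cap S_1,\qquad f=s_0/s_1 .
\]
The variety $V/G$ is smooth along $\bar C$, and the conormal bundle of $\bar C$ has rank $\ge2$.
So $\{s_0=0\}$ is smooth along $\bar C$ and transversal there to the branch divisor.
Thus $S_0$ is smooth along $G\cdot C$. By Bertini's theorems, the preimages of $S_0$ and $Z$ in $\tilde V$ are smooth
and irreducible. In particular, $Z$ is reduced and irreducible. It does not meet $C\cap\Delta$.

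Let $W$ and $\tilde W$ be the blowups of $V$ and $\tilde V$ along $Z$ and its preimage. The function $f$ defines
morphisms from both to $\PP^1$, and we write $F$ for the class of a fibre. The fibre of $W$ over $0$ is isomorphic
to $S_0$, and we regard $C$ as a curve in it. The varieties $W$ and $\tilde W$ are isomorphic near $G\cdot C$.

The system $\FFF_{\tilde W}$ is free. With respect to $(V,\frac2k\FFF)$, the exceptional divisor over $Z$ has
discrepancy $1-2/k>0$, and the other exceptional divisors on $\tilde W$ have the same discrepancies as with respect to $V$.
Hence
\begin{equation}\label{eq-pencil-terminal}
\text{the pair }\ (V,\tfrac2k\FFF)\ \text{ is terminal.}
\end{equation}
\end{case}

\begin{lemma}\label{lem-stab}
\textup{(i)} The pencil $\FFF$ consists of all members of $|H|$ that contain $Z$.

\textup{(ii)} An automorphism of $V$ preserves both $S_0$ and $Z$ if and only if it lies in $G$.
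\end{lemma}

\begin{proof}
Part (i) follows from the Koszul resolution of $\III_Z(H)$ and the vanishing $H^1(V,\OOO_V(-H))=0$.

For (ii), let $A\subset\Aut(V)$ be the stabilizer of $S_0$. It contains $G$ and acts linearly in the embedding given by
$|\frac12H|$. In this embedding $S_0$ is irreducible and lies in no hyperplane, so $A$ acts faithfully on $S_0$.
By adjunction $S_0$ is of general type, so $A$ is finite.
Let $g\in A\setminus G$. For a general point $y\in S_0$ we have $gy\notin G\cdot y$.
So some section of $\bar H$ vanishes at $y$ but not at $gy$.
Therefore the sections of $\bar H$ that cut out a $g$-invariant divisor on $S_0$ lie in a proper closed subset.
A general $s_1$ avoids these finitely many subsets.
\end{proof}

The next proposition is the main estimate.

\begin{proposition}\label{prop-estimate}
There is $\varepsilon>0$ with the following property. If $\MMM$ is a mobile system on $V$ and
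$\MMM_W\cdot gC\le\varepsilon\,\nu(\MMM)$ for some $g\in G$, then $\MMM$ is tame and its base locus contains $Z$.
\end{proposition}

\begin{proof}
Put $M=\MMM_{\tilde W}$ and $\nu=\nu(\MMM)$. Fix a very ample divisor $L$ on $\tilde W$ and a norm on
$N^1(\tilde W)_\RR$. The constants implied by $O(\cdot)$ do not depend on $\MMM$ or $\varepsilon$. Put
\[
\delta=M\cdot F\cdot L^{n-2}.
\]

\emph{Step 1: $\delta=O(\varepsilon\nu)$.}
The group $\Pic(\tilde W)$ is generated by $F$ and $\Pic(\tilde V)$. Both $gC$ and the $1$-cycle $F\cdot H^{n-2}$
have degree zero on $F$ and on the exceptional divisors of $\tilde V\to V$.
By Lemma \ref{lem-curve}(ii) they are numerically proportional. Thus $M\cdot F\cdot H^{n-2}=O(\varepsilon\nu)$.

Since $H$ is big, there are $r>0$ and an effective divisor $D\sim rH-L$.
The divisor $D$, a general fibre, and a general member of the mobile system $M$ intersect properly.
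As $H$ and $L$ are nef, we get $M\cdot F\cdot(rH-L)\cdot H^i\cdot L^j\ge0$ for $i+j=n-3$.
Hence $\delta\le r^{n-2}\,M\cdot F\cdot H^{n-2}$.

\emph{Step 2: $\mult_yM\le\delta$ for all $y\in\tilde W$.}
Let $R$ be an irreducible component of a fibre of $f$. A general member of $M$ does not contain $R$, so it cuts out an
effective cycle on $R$. This holds for all components of the fibre, so
\begin{equation}\label{eq-components}
0\le M\cdot R\cdot L^{n-2}\le\delta .
\end{equation}
If $y\in R$, then $\mult_yM$ is at most the multiplicity of this cycle at $y$, which is at most its degree.

\emph{Step 3: $M/\nu=F/k+O(\varepsilon)$ in $N^1(\tilde W)_\RR$.}
Fix a smooth fibre $F_1$ and consider the linear map
\[
\rho:N^1(\tilde W)_\RR\longrightarrow N^1(F_1)_\RR\oplus\bigoplus_R\RR,\qquad
P\longmapsto\bigl(P|_{F_1},\ (P\cdot R\cdot L^{n-2})_R\bigr),
\]
where $R$ runs over the components of the reducible fibres. We claim that $\ker\rho=\RR F$.
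The Kawamata--Viehweg theorem on $\tilde V$ gives $H^2(\OOO_{\tilde V}(-H))=0$, because $n\ge3$.
So the smooth fibres have $H^1(\OOO)=0$. A divisor in $\ker\rho$ is numerically trivial on all smooth fibres,
hence torsion on them. Therefore it is $\QQ$-linearly equivalent to a combination of components of fibres.
By Zariski's lemma, applied on a surface cut out by general members of $|L|$, its class is a multiple of $F$.
Since $\rho$ is defined over $\QQ$, the claim follows.

The class $M|_{F_1}$ is effective of degree $\delta$, so its norm is $O(\delta)$.
Together with \eqref{eq-components} this gives $\rho(M)=O(\delta)$. Hence $M=mF+O(\delta)$ for some real $m$.
Intersecting with $H^{n-1}$ we find $m=\nu/k+O(\delta)$. Now apply Step 1.

\emph{Step 4.} Put $c=2/\nu$, so that $cM=\frac2kF+O(\varepsilon)$.
The discrepancy of an exceptional divisor of $\tilde W\to V^{\mathrm q}$ with respect to $(V^{\mathrm q},c\MMM)$ is an
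affine linear function of the class $cM$. By \eqref{eq-pencil-terminal} it is positive at $\frac2kF$.
So for small $\varepsilon$ all these discrepancies are positive. By Steps 1 and 2 we also have $c\mult_yM<1$ for all $y$,
so that $(\tilde W,cM)$ is terminal. Hence $(V^{\mathrm q},c\MMM)$ is terminal.

Further, $K+c\MMM=-K+O(\varepsilon)$ in $\Cl(V)\otimes\RR$. By Remark \ref{rem-interior}, $\MMM$ is tame.
Finally, $\mult_Z\MMM$ is a linear function of the class of $M$, and it takes the value $1$ at $F$.
So it is positive for small $\varepsilon$.
\end{proof}

\section{Construction of rigid points}\label{sec-constr}
Fix $\varepsilon$ as in Proposition \ref{prop-estimate}. We keep the name $C$ for the proper transforms of $C$ and for
its isomorphic images in quotients.

\begin{case}\label{cost}
We shall blow up, in several stages, $G$-invariant subvarieties of codimension $2$ that cross $C$ wherever they meet it.
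Every irreducible component of a centre will be the proper transform of a subvariety $\Gamma\subset V$ of codimension $2$.
The \emph{cost} of a stage is the sum of the numbers $w(\Gamma)$ of Lemma \ref{lem-mult} over all crossing points on $C$,
where $\Gamma$ is the component through that point.
By \ref{crossing} and Lemma \ref{lem-mult}, a stage of cost $\eta$ lowers the degree of any mobile system $\MMM$
on any translate $gC$ by at most $\eta\,\nu(\MMM)$.

Each stage depends on an integer $b>0$. The centres are cut out by sections of $L+bF$, where $L$ is a fixed ample divisor.
\emph{Since $F\cdot C=0$, the number of crossing points does not depend on $b$}, while the degrees of the centres tend
to infinity with $b$. We choose $b$ at the $j$-th stage, $j\ge1$, so that its cost is at most $2^{-j}\varepsilon$.
\end{case}

\begin{case}\textbf{Separating the translates of $C$.}\label{stage0}
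If $\Delta=\varnothing$, put $W_1=W$. Otherwise let $\Pi\subset W/G$ be the image of the finite set $C\cap\Delta$.
Take an ample divisor $L_0$ on $W/G$ whose sections vanishing on $\Pi$ generate the ideal of $\Pi$ and embed its complement.
Let $\beta$ be the pull-back to $W$ of a general section of $L_0+bF$ vanishing on $\Pi$.
For each component $\Delta_i$ of the proper transform of $\Delta$, the intersection $\Delta_i\cap\{\beta=0\}$ is irreducible and
generically reduced by Bertini's theorem, because $\dim\Delta_i\ge2$. It is not contained in the exceptional locus of $W\to V$.
Its degree is $(L_0+bF)\cdot\Delta_i\cdot(-K)^{n-2}$, which tends to infinity with $b$.
Let $W_1$ be the normalized blowup of $W$ along $\Delta\cap\{\beta=0\}$.

Let $p\in C\cap\Delta$ and let $z$ be a local equation of $\Delta$ on which the stabilizer $G_p$ acts by a faithful character.
By Lemma \ref{lem-curve}(i), both $z$ and the invariant function $\beta$ have simple zeros on $C$ at $p$.
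So the centre crosses $C$, and the coordinate $z/\beta$ has a finite non-zero value on the proper transform of $C$ over $p$.
Hence the blowup separates the curves $gC$, $g\in G_p$.

Thus the translates of $C$ on $W_1$ are pairwise disjoint. Put $Y=W_1/G$.
Then $C$ embeds into the smooth locus of $Y$, and $W_1\to Y$ is \'etale over a neighbourhood of $C$.
The function $f$ descends to a morphism $Y\to\PP^1$ that maps $C$ to $0$.
\end{case}

\begin{case}\textbf{Cutting out $C$ by functions.}\label{stage1}
Fix a divisor $L$ on $Y$ that is at least twice a very ample one, and whose sections vanishing on $C$ generate the ideal of
$C$ and embed its complement. Choose general sections
\[
\alpha_1,\dots,\alpha_n\in H^0(Y,\III_C(L+bF)),\qquad \beta_1,\dots,\beta_n\in H^0(Y,\OOO_Y(L+bF)),
\]
and put $\Gamma_j=\{\alpha_j=\beta_j=0\}$.
By Bertini's theorem applied twice, the preimage of $\Gamma_j$ in $W_1$ is irreducible and generically reduced;
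here again $n\ge3$ is used. It is not contained in the exceptional locus of $W_1\to V$. Its degree, computed on $W_1$, is
\begin{equation}\label{eq-degree}
(L^2+2b\,L\cdot F)\cdot(-K)^{n-2}.
\end{equation}
This tends to infinity with $b$, because $L$ is ample and $-K$ is nef and big on $F$.

The conormal bundle of $C$ has rank $n-1\ge2$. So each $\alpha_j$ has non-zero differential at every point of $C$,
and the $n$ sections $\alpha_j$ generate $\III_C(L+bF)$ along $C$.
Each $\beta_j$ has $L\cdot C$ simple zeros on $C$, and these zeros are distinct for distinct $j$.
So $\Gamma_j$ crosses $C$ at $L\cdot C$ points, and the $\Gamma_j$ are smooth and disjoint near $C$.

Blow them up in a neighbourhood of $C$. By \ref{crossing}, the functions $\alpha_j/\beta_j$ are regular near the proper
transform of $C$ and generate its ideal. Let $U_1$ be a neighbourhood of $C$ on which this holds.
\end{case}

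\begin{case}\textbf{Adjusting the normal bundle.}\label{stage2}
Take a general point $p\in C$, and let $\Gamma\subset Y$ be the common zero locus of two general sections of $L+bF$
vanishing at $p$. As in \ref{stage1}, its preimage in $W_1$ is irreducible of degree \eqref{eq-degree}.
It meets $C$ only at $p$, and it crosses $C$ there with a general tangent space.
Blowing it up replaces the normal bundle $\bigoplus\OOO(c_i)$ of $C$ with the kernel of a general map to $\CC_p$.
Let $c_1$ be the largest of the $c_i$. After an automorphism of the bundle, this map vanishes on all summands but the first.
So the effect is to replace $c_1$ with $c_1-1$.

We repeat this operation at distinct points, each time as a new stage. The numbers $c_i$ eventually differ by at most one,
and afterwards they decrease in turn. So after $s\ge1$ steps the normal bundle has the form \eqref{eq-normal}.
Shrink $U_1$ so that the $s$ centres are smooth and disjoint in it, and let $U\to U_1$ be their blowup.
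By Lemma \ref{lem-contract}, the curve $C\subset U$ is contractible. Each exceptional divisor of $U\to U_1$ has degree $1$ on $C$.

Apply Proposition \ref{prop-antiflip} to obtain $B^+\subset U^+$. We may shrink $U$ so that $f$ is regular on it and
the normalization $\hat U$ of $U$ in $\CC(V)$ is an \'etale $G$-cover of $U$.
The total cost of all stages is at most $\varepsilon$. Hence, for every mobile system $\MMM$ on $V$ and every $g\in G$,
\begin{equation}\label{eq-cost}
\MMM_{\hat U}\cdot gC\ \ge\ \MMM_W\cdot gC-\varepsilon\,\nu(\MMM).
\end{equation}
\end{case}

\begin{case}\textbf{The variety $X$.}\label{def-X}
Let $X^\circ$ be the normalization of $U^+$ in $\CC(V)$ and let $B\subset X^\circ$ be the preimage of $B^+$.
Over $U^+\setminus B^+$ this cover is the pull-back of $\hat U\to U$, so it is \'etale there.
By purity of the branch locus it is \'etale everywhere. Thus $X^\circ$ and $B$ are smooth, $B$ is projective, and $G$ acts
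freely on $X^\circ$. The natural birational map $\chi:X^\circ\dashrightarrow V$ is regular outside $B$.
The function $f$ comes from $U_0$ and vanishes at $o$. Hence
\begin{equation}\label{eq-f}
\text{$f$ is regular on $X^\circ$ and vanishes on $B$.}
\end{equation}

Take a $G$-equivariant projective compactification of $X^\circ$. Its boundary is disjoint from $B$.
By equivariant resolution of singularities and of indeterminacies, with centres in the boundary, we obtain
a smooth projective $G$-variety $X\supset X^\circ$ such that $\chi$ is regular on $X\setminus B$.
The triple $(X,B,\chi)$ is our rigidification.
\end{case}

\begin{proposition}\label{prop-key}
Let $\MMM$ be a mobile system on $V$. Suppose that some point $x\in B$ is not a base point of $\MMM_X$.
Then $\MMM$ is tame and its base locus contains $Z$.
\end{proposition}

\begin{proof}
Let $\tilde X$ be the blowup of $X^\circ$ along $B$. It is an \'etale cover of the variety $\tilde U$ of
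Proposition \ref{prop-antiflip}, so there is a birational morphism $\psi:\tilde X\to\hat U$.
Let $E\subset\tilde X$ be the exceptional divisor over the component of $B$ through $x$, and let $\ell$ be a general fibre of $E$.
Then $E\cdot\ell=-1$, the curve $\ell$ meets no other $\psi$-exceptional divisor, and $\psi$ maps $\ell$ isomorphically onto
some translate $gC$.

A general member of $\MMM_X$ does not contain this component of $B$. So its proper transform misses $\ell$, and
\[
0=\MMM_{\tilde X}\cdot\ell=\MMM_{\hat U}\cdot gC+\mult_E\psi^*\MMM_{\hat U}\ \ge\ \MMM_{\hat U}\cdot gC .
\]
By \eqref{eq-cost} we get $\MMM_W\cdot gC\le\varepsilon\,\nu(\MMM)$. Now apply Proposition \ref{prop-estimate}.
\end{proof}

\section{Proof of Theorems \ref{th-main} and \ref{th-torelli}}\label{sec-proof}
The triple $(X,B,\chi)$ was constructed in \ref{def-X}. It remains to study birational maps defined at a point $x\in B$.

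\begin{proof}[Proof of Theorem \textup{\ref{th-main}(ii)}]
Suppose that a birational map $\psi:X\dashrightarrow V'$ to a Fano variety is defined at $x$.
Let $\MMM'=|-\nu'K_{V'}|$ be very ample, and let $\MMM$ be its proper transform on $V$.
Then $x$ is not a base point of $\MMM_X$. By Proposition \ref{prop-key}, $\MMM$ is tame and its base locus contains $Z$.
Since $\MMM'$ is free, the pair $(V',\frac2{\nu'}\MMM')$ is terminal. By Lemma \ref{lem-NF}, the map
$\psi\circ\chi^{-1}$ is an isomorphism. But then $\MMM$ is free, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{th-torelli}}]
We mark the objects attached to $X'$ with primes. Let $\varphi$ be defined at $x\in B$ and put
$g=\chi'\circ\varphi\circ\chi^{-1}$. The map $\chi'$ is regular outside $B'$, so Theorem \ref{th-main}(ii) gives
$\varphi(x)\in B'$. By \eqref{eq-f}, the function $f'\circ\varphi$ is regular at $x$ and vanishes there.

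Let $\MMM$ be the proper transform on $V$ of the pencil $\FFF'$. On $X$ it is the pencil defined by $f'\circ\varphi$,
so $x$ is not one of its base points. By Proposition \ref{prop-key}, $\MMM$ is tame and its base locus contains $Z$.
By \eqref{eq-pencil-terminal} and Lemma \ref{lem-NF}, $g$ is an isomorphism.

It follows that $g(Z)\subset Z'$. Both varieties are irreducible of codimension $2$, so $g(Z)=Z'$.
Comparing degrees gives $k=k'$. By Lemma \ref{lem-stab}(i), $g$ maps $\FFF$ to $\FFF'$.
Thus $f'\circ\varphi$ is a fractional linear function of $f$. Both functions vanish at $x$, and therefore $g(S_0)=S_0'$.
By Lemma \ref{lem-stab}(ii) we conclude that $gGg^{-1}=G'$.

For the last assertion, an isomorphism of $\CC$-algebras $\OOO_{X',x'}\to\OOO_{X,x}$ extends to the fraction fields.
It gives a birational map $X\dashrightarrow X'$ defined at $x$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{th-main}(i)}]
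The elements of $G$ act regularly on $X$. Conversely, let $\varphi$ be a birational self-map of $X$ defined at $x$.
The previous proof, with $X'=X$, shows that $\chi\circ\varphi\circ\chi^{-1}$ is an automorphism of $V$ preserving $S_0$ and $Z$.
By Lemma \ref{lem-stab}(ii), it lies in $G$.
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{cor-rational}}]
Apply Theorem \ref{th-main} to $V=\PP^n$ and $G=\{1\}$. The first assertion is (i).
An isomorphism $\OOO_{X,y}\to\OOO_{X,x}$ with $x,y\in B$ gives a birational self-map that is defined at $x$ and sends $x$ to $y$.
This map is the identity. Hence $x=y$, and the isomorphism is the identity.
\end{proof}

\end{document}
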